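\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title[Fractional almost finiteness with few partitions]{Fractional almost finiteness with few partitions. \\ Cantor actions and triangulations of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph of vertex degree at most $d$ is fractionally almost finite if, for each $\eps>0$, it has a list of bounded partitions such that every edge is cut by at most an $\eps$-fraction of them. We prove that $O(\eps^{-2}\log d)$ partitions always suffice, with an absolute constant, and that the dependence on each parameter is optimal. For free Cantor actions of finitely generated amenable groups the partitions can be taken clopen, so on the Cayley graphs of these groups they are computed by constant-time distributed algorithms. As an application, we show that every triangulation of the $n$-torus has exponentially many vertices, and even a vertex of exponential degree. The same holds for every closed aspherical manifold whose fundamental group has Property A. Also, in every tiling of $\R^n$ by uniformly bounded sets of arbitrary shapes, some tile meets exponentially many others.
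\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and basic definitions}

Cutting a sparse graph into bounded pieces along few edges is a basic step in graph limit theory, in the study of Cantor actions and in the design of local algorithms. In the measurable theory one partition is enough, since a set of small measure can be ignored. In Elek's qualitative theory \cite{E1} no edge can be ignored, and one needs a list of partitions which serves each edge most of the time. Two numbers describe such a list: the size of the pieces and the number of partitions. The first can be arbitrarily large, already for amenable groups with a fixed number of generators. We show that the second has a universal bound, and that this bound has consequences in topology.

\subsection{Fractional almost finiteness}
Our graphs are countable and simple, with vertex degrees at most $d$, where $d\geq 2$. Logarithms are natural. A partition of the vertex set is {\bf bounded} if the diameters of its classes, measured in the whole graph, have a common finite bound. It {\bf cuts} an edge if the two ends lie in different classes.

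\begin{definition}
An {\bf $\eps$-system of length $T$} in a graph $G$ is a list of bounded partitions $\cP_1,\dots,\cP_T$ such that each edge is cut by at most $\eps T$ of them. We call $G$ {\bf fractionally almost finite} if it has an $\eps$-system for every $\eps>0$. The least length of an $\eps$-system is denoted by $T_\eps(G)$.
\end{definition}

\noindent
The notion was introduced in \cite{E1}, where boundary vertices are counted instead of edges. This changes $\eps$ by a factor of at most $d$. Recall that $G$ has {\bf Property A} \cite{Yu} if for every $\delta>0$ there are $r\geq1$ and probability measures $p_x$, supported in the balls $B_r(x)$, such that $\|p_x-p_y\|_1\leq\delta$ for adjacent $x,y$. The two properties are equivalent (see \cite{E2,ET1}; we will not assume this). Examples include the Cayley graphs of amenable groups and of linear groups \cite{GHW}. Throughout the paper we write
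$$N(\eps,d):=\left\lceil 2\cdot 10^4\,\eps^{-2}\log(2d)\right\rceil .$$

\begin{theorem}\label{main}
Let $G$ be a graph of vertex degree at most $d$ which is fractionally almost finite or has Property A. Then $T_\eps(G)\leq N(\eps,d)$ for every $0<\eps<1$.
\end{theorem}

\noindent
If one samples from a long list and applies the Local Lemma, one loses the logarithm of the size of the pieces. The point of Theorem \ref{main} is that no such quantity appears. Neither of the two remaining factors can be improved.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item For each $n\geq1$ there is a fractionally almost finite graph $G$ of degree $3^n-1$ with $T_\eps(G)\geq n+1$ for all $\eps<1/2$.
\item There are constants $d_0$ and $c>0$ such that for each $0<\eps<1$ some fractionally almost finite graph $G$ of degree at most $d_0$ has $T_\eps(G)\geq c\,\eps^{-2}$.
\end{enumerate}
\end{theorem}

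\subsection{Cantor actions and distributed algorithms}
Let $\Gamma$ be a group with a symmetric generating set $\Sigma$, $|\Sigma|\leq d$, acting continuously on a totally disconnected compact metric space $X$. As in \cite{E1}, the action is {\bf stable} if the fixed point set of each group element is open. Free actions are stable. We view each orbit as a graph, joining $x$ to $\sigma x\neq x$ for $\sigma\in\Sigma$. A partition of $X$ into subsets of orbits is {\bf clopen} if, for each $g\in\Gamma$, the set of points $x$ lying in the same class as $gx$ is clopen.

\begin{definition}\label{orbam}
The action is {\bf orbitwise amenable} if for each $\delta>0$ there is a locally constant map $x\mapsto q_x$ to the finitely supported probability measures on $\Gamma$, such that the measures $p_x=\sum_g q_x(g)\delta_{gx}$ satisfy $\|p_x-p_{\sigma x}\|_1\leq\delta$ for all $x\in X$, $\sigma\in\Sigma$.
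\end{definition}

\noindent
Topologically amenable actions have this property (see \cite[Section 3.1]{E1}). If $\Gamma$ is amenable, one can take $q_x$ to be the uniform measure on a F{\o}lner set.

\begin{theorem}\label{cantor}
For every stable, orbitwise amenable action and every $0<\eps<1$, the orbit graphs have an $\eps$-system of length $N(\eps,d)$ consisting of bounded clopen partitions of $X$.
\end{theorem}

\noindent
In particular, on the Cayley graph of any amenable group such a system is produced by a constant-time distributed algorithm (Corollary \ref{ctda}).

\subsection{Tilings and triangulations}
The $n$-torus has a triangulation with $2^{n+1}-1$ vertices, due to K\"uhnel and Lassmann \cite{KL}. It is an old problem to determine how many vertices are needed (see \cite{Lu}). The best lower bound known to us is quadratic in $n$ \cite{AM}. Exponential growth cannot be taken for granted: the real projective space, which has the same mod $2$ cup length, has triangulations of subexponential size \cite{AAK}. We prove that for the torus the growth is exponential, and that the obstruction is local. Put $c_0=1/125000$.

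\begin{theorem}\label{torus}
Consider a locally finite cover of $\R^n$ by closed sets of uniformly bounded diameter. If each set meets at most $d$ of the others, then $d>\frac12 e^{c_0n}$. In particular, every triangulation of the $n$-torus has a vertex of degree greater than $\frac12e^{c_0n}$.
\end{theorem}

\noindent
Nothing is assumed about the shapes or the volumes of the sets. The next theorem applies, for instance, to nilmanifolds and to hyperbolic manifolds.

\begin{theorem}\label{aspherical}
Let $Y$ be a finite connected simplicial complex with vertex degrees at most $d$. Suppose that its universal cover is contractible and that $\pi=\pi_1(Y)$ has Property A. Then the cohomological dimension of $\pi$ satisfies $\cd(\pi)<c_0^{-1}\log(2d)$. In particular, if $Y$ is a closed $n$-manifold, then $d>\frac12e^{c_0n}$.
\end{theorem}

\noindent
We have not tried to optimize the constants.

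\subsection{The method and earlier work}
Elek \cite{E1} constructed distributed systems of F{\o}lner partitions for doubling graphs. Elek and Tim\'ar \cite{ET1} characterized strong almost finiteness by Property A together with a F{\o}lner condition. Recently, Glasner and Liu \cite{GL} proved that all free Cantor actions of infinite amenable groups are almost finite, and Elek and Tim\'ar \cite{ET2} treated minimal amenable ample groupoids. These theorems concern the existence of F{\o}lner tilings. We ask how many partitions are needed, and our pieces need not be F{\o}lner sets. Quantitative decompositions under volume growth assumptions were obtained by Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} in their work on Weiss's hyperfiniteness question. We do not settle that question, but see Remark \ref{weiss}.

We choose the partitions one at a time. Whenever an edge is cut, its weight is multiplied by $1+\eta$. The potential that we follow is the norm of the weighted adjacency operator. It is at most $d$ at the start, and it dominates each individual weight. So we need a partition that hardly increases the norm. It must work against all the functions that nearly attain the norm, and we obtain it by greedily removing \emph{minimal} sets of small boundary, measured with respect to a positive supersolution.

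Several ingredients are borrowed. Multiplicative weights and the ground state transform are classical, and spectral potentials are used for sparsification in \cite{BSS}. We use the coarea proof of Cheeger's inequality \cite{Do}, which Alon and Klartag \cite{AK} applied to build economical partitions of tori. Lemma \ref{random} is correlated sampling \cite{KT}, and Lemma \ref{onl} is a simple case of operator norm localization \cite{CTWY}. The lower bound combines the Gaussian rotation argument of Kindler and O'Donnell \cite{KO} with degree reduction by expanders \cite{PY}.

\section{Carving a weighted graph}\label{carving}
In this section we construct a single partition and estimate its effect on the potential.

\subsection{Small sets}
Let $G=(V,E)$ be a graph. A family $\cS$ of finite subsets of $V$, closed under taking subsets, is {\bf $\delta$-fragmenting} if there is a random partition of $V$ into members of $\cS$ which cuts each edge with probability at most $\delta$. Then, for any finitely supported nonnegative weight on the edges, some partition into members of $\cS$ cuts at most a $\delta$-fraction of the total weight.

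\begin{lemma}\label{random}
Suppose that $G$ is fractionally almost finite or has Property A. For each $\delta>0$ there is an integer $K(\delta)\geq1$ such that the sets of diameter at most $K(\delta)$ form a $\delta$-fragmenting family.
\end{lemma}
\begin{proof}
In the first case, pick a random member of a $\delta$-system. In the second case, let $p_x$ and $r$ be as in the definition. Take a Poisson process of unit intensity on $V\times[0,1]\times[0,\infty)$. Among its points $(z,s,t)$ with $s<p_x(z)$, choose the one with the least $t$, and label $x$ by $z$. The label classes have diameter at most $2r$. Two vertices $x,y$ get the same label if the earliest point with $s<\max(p_x,p_y)(z)$ also satisfies $s<\min(p_x,p_y)(z)$. For an edge, this fails with probability $\|p_x-p_y\|_1/\|\max(p_x,p_y)\|_1\leq\delta$.
\end{proof}

\subsection{Weights and supersolutions}
Let $a:E\to[1,\infty)$ be bounded, and let $A$ be the operator on $\ell^2(V)$ given by $A\psi(x)=\sum_{y\sim x}a(xy)\psi(y)$. Its norm is the supremum of $\langle\psi,A\psi\rangle$ over the nonnegative, finitely supported unit vectors $\psi$.

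\begin{lemma}\label{onl}
Suppose that the sets of diameter at most $L$ form a $\delta$-fragmenting family, $\delta<1$. Suppose also that $\langle\psi,A\psi\rangle\leq\lambda\|\psi\|^2$ for all $\psi\geq0$ supported in such a set. Then $\|A\|\leq\lambda/(1-\delta)$.
\end{lemma}
\begin{proof}
Let $\psi\geq0$ be finitely supported. Give the edge $xy$ the weight $a(xy)\psi(x)\psi(y)$, and choose a partition cutting at most a $\delta$-fraction of the weight. Summing over its classes $P$,
$$(1-\delta)\langle\psi,A\psi\rangle\leq\sum_P\langle \psi1_P,A\psi 1_P\rangle\leq\lambda\|\psi\|^2.\qedhere$$
\end{proof}

Fix $\rho>\|A\|$. A {\bf supersolution} is a function $u:V\to(0,\infty)$ with $Au\leq\rho u$ pointwise. Supersolutions exist. Indeed, on the component of a vertex $z$ we may use the Green function
\begin{equation}\label{green}
g_z(y)=\sum_{k\geq0}\rho^{-k}A^k(y,z).
\end{equation}
Since $a\geq1$, any supersolution satisfies
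\begin{equation}\label{harnack}
u(y)\leq\rho\,u(x)\quad\text{for adjacent }x,y.
\end{equation}
Given $u$, we put
$$m(x)=\rho\,u(x)^2,\qquad c(xy)=a(xy)u(x)u(y).$$
Then
\begin{equation}\label{mass}
\sum_{y\sim x}c(xy)\leq m(x).
\end{equation}
We extend $m$ and $c$ additively, and write $c(P,Q)$ for the weight of the edges between disjoint sets $P$ and $Q$. For a finite nonempty set $P\subseteq W\subseteq V$, let
$$r_u(P,W)=\frac{c(P,W\setminus P)}{m(P)}\in[0,1].$$

\subsection{The carving rule}
Fix $0<\gamma\leq1/32$ and write $\gamma_j=2^j\gamma$, $J=\lceil\log_2(1/\gamma)\rceil$. Fix a $\gamma/4$-fragmenting family, whose members we call {\bf small}, and a range $L\in\{1,2,\dots,\infty\}$.

A {\bf price} is a function $r(P,W)\in[0,1]$, defined for nonempty small sets $P$ and sets $W\supseteq P$. For Theorem \ref{main} the price will be $r_u$. For Theorem \ref{cantor} it will be an approximation of $r_u$ that can be computed locally. The {\bf level} of $P$ in $W$ is the least $j\geq0$ with $r(P,W)\leq\gamma_j$. It is at most $J$.

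\begin{definition}
A nonempty small set $P\subseteq W$ is {\bf removable} from $W$ if
\begin{itemize}
\item[(R1)] no nonempty small set $Q\subseteq W$ at distance at most $L$ from $P$ has a smaller level than $P$, and
\item[(R2)] each nonempty proper subset of $P$ has a larger level than $P$.
\end{itemize}
A {\bf carving} is a sequence $V=W_0\supseteq W_1\supseteq\dots$ with empty intersection, together with a partition of each $W_t\setminus W_{t+1}$ into sets removable from $W_t$. These sets are the {\bf pieces}. The level of a piece is its level at the time of its removal.
\end{definition}

\begin{lemma}\label{exist}
If $G$ is finite, each nonempty $W$ has a removable subset. If $L<\infty$ and the small sets have diameter at most $K$, then for each $x\in W$ some subset of $B_{J(L+K)}(x)$ is removable from $W$. In both cases carvings exist.
\end{lemma}
\begin{proof}
Start from $P=\{x\}$. If (R1) or (R2) fails, replace $P$ by a set witnessing the failure. The level never increases. It drops at each failure of (R1), and the size drops at each failure of (R2). So the procedure stops, after at most $J$ moves of the first kind. This proves the first two statements. To get a carving, enumerate the vertices, and for each vertex $x$ in turn remove such sets, one at a time, until $x$ is gone. Balls are finite, so each vertex requires finitely many steps.
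\end{proof}

\begin{definition}\label{accurate}
A price $r$ is {\bf accurate} on $D\subseteq V$ if there are a supersolution $u$ and a number $0\leq\tau\leq\gamma/4$ such that, for each small set $P$ meeting $D$,
\begin{itemize}
\item $2\tau\,m(P)\leq\gamma\,m(x)$ for all $x\in P$,
\item $|r(Q,W)-r_u(Q,W)|\leq\tau$ whenever $\emptyset\neq Q\subseteq P$ and $W\supseteq Q$.
\end{itemize}
\end{definition}
\noindent
The price $r_u$ is accurate on every set, with $\tau=0$.

\subsection{The main estimate}
\begin{proposition}\label{key}
Let $C$ be the set of edges cut by the pieces of a carving, and let $\eta=\gamma/130$. Let $A'$ be the operator of the weight $a'=(1+\eta1_C)a$. Suppose that $D$ is a finite set of diameter at most $L$ on which the price is accurate. Then for all $\psi\geq0$ supported in $D$,
$$\langle\psi,A'\psi\rangle\leq(1+6\gamma\eta)\,\rho\,\|\psi\|^2.$$
\end{proposition}

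\begin{proof}
Let $u$ and $\tau$ be as in Definition \ref{accurate}. Put $f=\psi/u$ and
$$M=\sum_xm(x)f(x)^2=\rho\|\psi\|^2,\qquad \cE=\sum_{xy\in E}c(xy)\big(f(x)-f(y)\big)^2.$$
Here and below each edge is counted once. By \eqref{mass},
\begin{equation}\label{ground}
\langle\psi,A\psi\rangle=2\sum_{xy\in E}c(xy)f(x)f(y)\leq M-\cE.
\end{equation}
For $W\subseteq V$, let $E(W)$ be the set of edges inside $W$ and let $M_W=\sum_{x\in W}m(x)f(x)^2$. The Cauchy--Schwarz inequality and \eqref{mass} give
\begin{equation}\label{cs}
\sum_{xy\in E(W)}c(xy)\,\big|f(x)^2-f(y)^2\big|\leq\sqrt{2\,\cE M_W}.
\end{equation}
Let $j(x)$ be the level of the piece containing $x$. We need two lemmas. The first one uses the minimality of the pieces.

\begin{lemma}\label{calib}
For every $F\subseteq D$,
$$c\big(C\cap E(F)\big)\leq2\sum_{x\in F}\gamma_{j(x)}m(x)+\sum_{xy\in E\setminus C}c(xy)\,|1_F(x)-1_F(y)|.$$
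\end{lemma}
\begin{proof}
Let $P$ be a piece of level $j$ which meets $F$, removed from $W=W_t$. By accuracy,
$$c(P,W\setminus P)\leq(\gamma_j+\tau)\,m(P).$$
The set $Q=P\setminus F$ is a proper subset of $P$. By (R2) and accuracy,
$$c(Q,W\setminus Q)\geq(\gamma_j-\tau)\,m(Q),$$
and this also holds if $Q$ is empty. The difference of the two left hand sides is $c(P\cap F,W\setminus P)-c(P\cap F,Q)$. Since $2\tau m(P)\leq\gamma_jm(P\cap F)$, we get
\begin{equation}\label{onepiece}
c(P\cap F,W\setminus P)\leq2\gamma_j\,m(P\cap F)+c(P\cap F,P\setminus F).
\end{equation}
An edge of $C\cap E(F)$ joins two pieces, and it is counted on the left of \eqref{onepiece} for a piece that is removed no later than the other. The edges in the last term lie inside $P$, so they are not in $C$. Now sum over the pieces meeting $F$.
\end{proof}

\noindent
The second lemma says that $f$ cannot put much mass on pieces of high level unless $\cE$ is large.

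\begin{lemma}\label{cheeger}
For every $j\geq1$,
$$\sum_{x:\,j(x)=j}m(x)f(x)^2\leq32\,\cE/\gamma_j^2.$$
\end{lemma}
\begin{proof}
We may assume that some piece of level $j$ meets $D$. Let $t$ be the first time at which such a piece is removed, and let $W=W_t$. The sum in question is at most $M_W$. Each nonempty small set $Q\subseteq D\cap W$ is within distance $L$ of that piece. By (R1), its level in $W$ is at least $j$, that is, $r(Q,W)>\gamma_j/2$. Therefore
$$c(Q,W\setminus Q)\geq(\gamma_j/2-\gamma/4)\,m(Q).$$
Let $F\subseteq D\cap W$. By \eqref{mass}, $c(E(F))\leq m(F)/2$. So we can partition $F$ into small sets while cutting edges of $E(F)$ of total weight at most $\gamma m(F)/8$. Summing the last inequality over these sets, we obtain
$$c(F,W\setminus F)\geq(\gamma_j/2-\gamma/4)\,m(F)-\gamma\,m(F)/4\geq\gamma_j\,m(F)/4.$$
Apply this to $F=\{x\in W: f(x)^2>s\}$ and integrate over $s>0$. Using \eqref{cs}, we find $\gamma_jM_W/4\leq\sqrt{2\,\cE M_W}$, and the lemma follows.
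\end{proof}

We return to the proposition. Apply Lemma \ref{calib} to $F=\{f^2>s\}$ and integrate over $s>0$. The left hand side becomes $\sum_{xy\in C}c(xy)\min(f(x),f(y))^2$. Since
$$f(x)f(y)\leq\min(f(x),f(y))^2+|f(x)^2-f(y)^2|,$$
we get
$$\sum_{xy\in C}c(xy)f(x)f(y)\leq2\sum_x\gamma_{j(x)}m(x)f(x)^2+\sum_{xy\in E}c(xy)\,|f(x)^2-f(y)^2|.$$
By Lemma \ref{cheeger}, the first term on the right is at most
$$2\gamma M+\sum_{j\geq1}64\,\cE/\gamma_j\leq2\gamma M+64\,\cE/\gamma.$$
By \eqref{cs}, the second term is at most $\sqrt{2\cE M}\leq\gamma M+\cE/(2\gamma)$. Together with \eqref{ground}, this gives
\begin{align*}
\langle\psi,A'\psi\rangle&=\langle\psi,A\psi\rangle+2\eta\sum_{xy\in C}c(xy)f(x)f(y)\\
&\leq M-\cE+\eta\,(6\gamma M+129\,\cE/\gamma)\leq(1+6\gamma\eta)M.\qedhere
\end{align*}
\end{proof}

\section{Short systems of partitions}\label{short}
Here we iterate Proposition \ref{key}. We prove Theorem \ref{main} together with the following finite version, in which the meaning of smallness is arbitrary.

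\begin{proposition}\label{finite}
Let $G$ be a finite graph of degree at most $d$, let $0<\eps<1$ and let $\cS$ be an $\eps/128$-fragmenting family. Then there are $T=N(\eps,d)$ partitions of $V$ into members of $\cS$ such that each edge is cut by at most $\eps T$ of them.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} and Proposition \ref{finite}]
Set $\gamma=\eps/32$, $\eta=\gamma/130$ and $T=N(\eps,d)$. For the theorem, the small sets are those of diameter at most $K=K(\gamma/4)$, and $L=K(\gamma\eta/2)$, in the notation of Lemma \ref{random}. For the proposition, the small sets are the members of $\cS$, and $L=\infty$.

Let $\rho_t=2d\,(1+8\gamma\eta)^t$. We define weights $a_t$ whose operators satisfy $\|A_t\|<\rho_t$. Let $a_0=1$, so that $\|A_0\|\leq d$. Given $a_t$, choose a supersolution $u$ for $A_t$ and $\rho_t$. Let $\cP_{t+1}$ be the partition into the pieces of a carving with the price $r_u$. Multiply the weights of the edges cut by $\cP_{t+1}$ by $1+\eta$ to obtain $a_{t+1}$. Then
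\begin{equation}\label{step}
\|A_{t+1}\|\leq\frac{1+6\gamma\eta}{1-\gamma\eta/2}\,\rho_t<\rho_{t+1}.
\end{equation}
In the finite case this is Proposition \ref{key} with $D=V$. In the other case we combine Proposition \ref{key} with Lemma \ref{onl}.

Suppose that an edge $e$ is cut by $k$ of the partitions $\cP_1,\dots,\cP_T$. Then
$$(1+\eta)^k=a_T(e)\leq\|A_T\|\leq2d\,(1+8\gamma\eta)^T.$$
Since $\log(1+\eta)\geq\eta/2$, it follows that
$$k\leq\frac{2\log(2d)}{\eta}+16\gamma T=\frac{8320\log(2d)}{\eps}+\frac{\eps T}{2}\leq\eps T.\qedhere$$
\end{proof}

\begin{remark}
The pieces have diameter at most $K(\eps/128)$. So any $\eps/128$-system can be traded for an $\eps$-system of length $N(\eps,d)$ without increasing the diameter bound.
\end{remark}

\section{Cantor actions and constant-time distributed algorithms}
In this section we carry out the construction by local rules. The difficulty is that a supersolution cannot, in general, be chosen as a continuous function on $X$. Only its ratios at nearby points are used, however, and amenability lets us choose these almost consistently.

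\subsection{The proof of Theorem \ref{cantor}}
By Definition \ref{orbam} and compactness, Lemma \ref{random} holds for all the orbits with the same $K(\delta)$. Fix $\gamma,\eta,K,L$ as in Section \ref{short}, and put $R=J(L+K)$.

By stability, the sets $\{x: gx=hx\}$ are clopen. Each point has a clopen neighbourhood $U$ such that every element $g$ of word length at most $2R$ either fixes $U$ pointwise or satisfies $gU\cap U=\emptyset$. So there is a locally constant colouring of $X$ by finitely many colours, in which distinct points of an orbit at distance at most $2R$ have different colours. We order the colours.

Suppose that the weight $a$ is locally constant, and that the supremum of $\|A\|$ over the orbits is less than $\rho$. We construct a carving whose pieces form a clopen partition, for a price which is accurate on every set of diameter at most $L$. Then the new weight is again locally constant, and \eqref{step} holds uniformly over the orbits. So the iteration of Section \ref{short} proves the theorem.

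\medskip\noindent
{\bf Step 1. The price.} Let $\tau=\gamma/(4d^{K+1}\rho^{2K})$. Small sets have at most $d^{K+1}$ points. By \eqref{harnack}, the first condition of Definition \ref{accurate} holds for every supersolution.

Take measures $p_o$, $o\in X$, as in Definition \ref{orbam}, with a parameter $\delta$ to be chosen. Using \eqref{green}, define a function on the orbit of $o$ by
$$u_o(y)=\prod_z g_z(y)^{p_o(z)}.$$
By H\"older's inequality, $u_o$ is a supersolution. The series \eqref{green} converges uniformly, so $o\mapsto u_o(ho)$ is continuous and positive for each $h\in\Gamma$.

Suppose that $o,o'$ are at distance at most $L+K$, and that $y,y'$ are points of the same orbit at distance at most $K+1$. By \eqref{harnack}, $|\log(g_z(y)/g_z(y'))|\leq(K+1)\log\rho$ for all $z$ in the orbit. Hence
$$\left|\log\frac{u_o(y)}{u_o(y')}-\log\frac{u_{o'}(y)}{u_{o'}(y')}\right|\leq\theta:=\delta(L+K)(K+1)\log\rho.$$
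For a small set $Q$, the number $r_u(Q,W)\in[0,1]$ is a quotient of two quadratic forms with nonnegative coefficients in the values of $u$ on $Q$ and its neighbours. Normalizing $u_o$ and $u_{o'}$ at a point of $Q$, we see that
\begin{equation}\label{close}
|r_{u_o}(Q,W)-r_{u_{o'}}(Q,W)|\leq e^{4\theta}-1\leq\tau/2,
\end{equation}
provided that $\delta$ is small enough.

Let $B$ be the ball of radius $K+1$ around the identity of $\Gamma$. For each pair of sets $\emptyset\neq S\subseteq S'\subseteq B$, the function $o\mapsto r_{u_o}(So,S'o)$ is continuous. Approximate it within $\tau/2$ by a locally constant function $h_{S,S'}:X\to[0,1]$. Given a nonempty small set $Q\subseteq W$, let $o$ be its point of least colour, and set
$$r(Q,W)=h_{S,S'}(o),\quad S=\{g\in B: go\in Q\},\quad S'=\{g\in B: go\in W\}.$$
If $D$ has diameter at most $L$ and $o'\in D$, then \eqref{close} shows that $r$ is accurate on $D$, with the supersolution $u_{o'}$.

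\medskip\noindent
{\bf Step 2. The carving.} We treat the colours in order, and spend $d^{R+1}$ rounds on each. In a round, every remaining point $x$ of the current colour removes a removable subset of $B_R(x)$. Such a subset exists by Lemma \ref{exist}, and we choose the one whose set of colours comes first lexicographically. The balls used in one round are pairwise disjoint. Since $|B_R(x)|\leq d^{R+1}$, all the points of a colour are gone by the end of its rounds.

There are finitely many rounds in total. Each decision depends only on the values of finitely many locally constant functions, and on membership in the current set $W_t$, at points within a bounded distance. By induction the sets $W_t$ are clopen, and so is the partition into pieces. \qed

\subsection{Algorithms on Cayley graphs}
A labeling of a graph is {\bf $k$-separating} if distinct vertices at distance at most $k$ have different labels. A constant-time distributed algorithm, in the sense of \cite[Section 7]{E1}, receives a $k$-separating labeling by a fixed finite set. The output of each vertex is a function of a labeled ball of fixed radius around it.

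\begin{corollary}\label{ctda}
Let $G$ be a Cayley graph of degree at most $d$ of an amenable group, and let $0<\eps<1$. Some constant-time distributed algorithm computes an $\eps$-system of length $N(\eps,d)$ in $G$.
\end{corollary}
\begin{proof}
Let $X$ be the space of sequences $(\varphi_j)_{j\geq1}$, where $\varphi_j$ is a $j$-separating labeling of $G$ by $\{1,\dots,d^{j+1}\}$. The shift action on $X$ is free, so Theorem \ref{cantor} applies. Since the partitions are bounded and clopen, there is $k$ such that the classes of a vertex are determined by $\varphi_1,\dots,\varphi_k$ on a ball of fixed radius around it. From any $k$-separating labeling by a fixed finite set, one obtains such labelings $\varphi_1,\dots,\varphi_k$ in a bounded number of rounds, by greedily recolouring one label class at a time.
\end{proof}

\section{Tilings, tori and aspherical complexes}
We now turn systems of partitions into open covers, and prove Theorems \ref{torus} and \ref{aspherical}. Note that $N(2/5,d)=\lceil c_0^{-1}\log(2d)\rceil$. So the inequality $n+1\leq N(2/5,d)$ implies $n<c_0^{-1}\log(2d)$, that is, $d>\frac12e^{c_0n}$.

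\subsection{The majority cover}
Let $Y$ be a locally finite simplicial complex. Using barycentric coordinates, we regard a point $q\in Y$ as a probability measure on the vertices. For a vertex set $P$, let $U_P=\{q\in Y: q(P)>1/2\}$. This is an open set contained in the union of the open stars of the vertices of $P$.

\begin{lemma}\label{majority}
Let $\cP_1,\dots,\cP_T$ be partitions of the vertices of $Y$ such that each edge is cut by at most $\eps T$ of them, where $\eps<1/2$. Then the sets $U_P$, for $P\in\cP_t$ and $1\leq t\leq T$, form an open cover of $Y$ of multiplicity at most $T$.
\end{lemma}
\begin{proof}
For fixed $t$ the sets are disjoint, which bounds the multiplicity. Any two vertices in the support of a point $q$ are equal or adjacent. So they share a class in at least $(1-\eps)T$ of the partitions. Hence
$$\frac1T\sum_{t=1}^T\ \max_{P\in\cP_t}q(P)\geq\frac1T\sum_{t=1}^T\sum_{P\in\cP_t}q(P)^2\geq1-\eps>\frac12,$$
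and $q$ is covered.
\end{proof}

\subsection{The proof of Theorem \ref{torus}}
We use Lebesgue's covering theorem: if no member of a finite open cover of an $n$-cube meets two opposite faces, then the cover has multiplicity at least $n+1$.

Call the members of the given cover tiles. After rescaling, they have diameter at most $1$. Let $\eps=2/5$, let $s=256n/\eps$, and let $Q$ be an axis-parallel cube of side $s+5$. Let $G$ be the intersection graph of the finitely many tiles meeting $Q$. Choose a point in each of these tiles. Call a set of tiles small if the chosen points lie in a common axis-parallel cube of side $s$.

The points of adjacent tiles are at distance at most $2$. So a randomly shifted grid of side $s$ separates them with probability at most $2n/s=\eps/128$. Proposition \ref{finite} gives $T=N(2/5,d)$ partitions into small sets, and Lemma \ref{majority} gives an open cover of the clique complex $Y$ of $G$.

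Replace the tiles by open neighbourhoods of radius less than $1$, so thin that the intersection graph does not change. A partition of unity subordinate to them defines a continuous map $Q\to Y$. The preimage of each set $U_P$ lies within distance $2$ of an axis-parallel cube of side $s$. So it does not meet two opposite faces of $Q$. Lebesgue's theorem gives $T\geq n+1$, proving the first statement.

A triangulation of the torus lifts to a periodic triangulation of $\R^n$ with the same vertex degrees. The closed stars of its vertices in the barycentric subdivision form a locally finite, uniformly bounded cover. Two of them meet exactly when the vertices are adjacent. So the second statement follows from the first. \qed

\subsection{The proof of Theorem \ref{aspherical}}
The $1$-skeleton of the universal cover $\widetilde Y$ is quasi-isometric to $\pi$, so it has Property A. By Theorem \ref{main} and Lemma \ref{majority}, $\widetilde Y$ has a locally finite, uniformly bounded open cover of multiplicity at most $T=N(2/5,d)$. The rest is the standard comparison with macroscopic dimension (cf.\ \cite{Gr}).

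Let $Z$ be the nerve of the cover, a locally finite complex of dimension less than $T$. A partition of unity gives a proper map $\alpha:\widetilde Y\to Z$. Since $\widetilde Y$ is contractible and has a cocompact group action, for each $r$ there is $r'$ such that every $r$-ball contracts inside the concentric $r'$-ball. Send each vertex of $Z$ to a point of the corresponding open set, and extend over the skeleta one at a time. This gives a proper map $\beta:Z\to\widetilde Y$ under which simplices have uniformly bounded images.

The map $\beta\alpha$ moves points by a bounded distance. Extending over skeleta again, we obtain a homotopy from $\beta\alpha$ to the identity with uniformly bounded tracks. Such a homotopy is proper. So the identity of $H^k_c(\widetilde Y;\Z)$ factors through $H^k_c(Z;\Z)$, which vanishes for $k\geq T$. Finally, $\cd(\pi)$ is the largest $k$ with $H_c^k(\widetilde Y;\Z)\neq0$, and it equals $n$ if $Y$ is a closed $n$-manifold \cite[Chapter VIII, Sections 6--8]{Br}. Thus $\cd(\pi)+1\leq T$. \qed

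\section{Lower bounds}
This section contains the proof of Theorem \ref{sharp}. All our examples are quasi-isometric to some $\Z^n$, so they are fractionally almost finite.

\subsection{The dependence on the degree}
Let $G$ be the intersection graph of the standard tiling of $\R^n$ by closed unit cubes. It has degree $3^n-1$. Given an $\eps$-system of length $T$ with $\eps<1/2$, pull back the cover of Lemma \ref{majority} to a sufficiently large cube, as in the proof of Theorem \ref{torus}. Lebesgue's theorem gives $T\geq n+1$. This is the first part of Theorem \ref{sharp}.

\subsection{The dependence on the error}
\begin{proposition}\label{gauss}
There are absolute constants $d_0$ and $c_1>0$ with the following property. For each $n\geq2$ there is a graph $G_n$ of degree at most $d_0$, quasi-isometric to $\Z^n$, such that for any $n$ bounded partitions of $G_n$ some edge is cut by at least $c_1\sqrt n$ of them.
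\end{proposition}

\noindent
This implies the second part of Theorem \ref{sharp}. Indeed, if $G_n$ has an $\eps$-system of length at most $n$, then repeating it cyclically gives $n$ partitions which cut each edge at most $2\eps n$ times. So $T_\eps(G_n)>n$ whenever $2\leq n<c_1^2/(4\eps^2)$.

\begin{proof}
The letters $C,C_0$ denote absolute constants, and $C$ may change from line to line.

\medskip\noindent
{\bf Step 1. A random path.} Let $\ell=\lceil\sqrt n\rceil$, $\theta=\pi/(2\ell)$, $\sigma=1/(2\sin(\theta/2))$ and $\sigma_0=\sigma\cos(\theta/2)$. Both $\sigma$ and $\sigma_0$ are of order $\sqrt n$. Let $\xi,\xi'$ be independent centered Gaussian vectors in $\R^n$ with covariance $\sigma^2I$, and put
$$\xi_i=\cos(i\theta)\,\xi+\sin(i\theta)\,\xi',\qquad0\leq i\leq\ell.$$
The step $\xi_{i+1}-\xi_i$ has the standard Gaussian density $\phi$. It is independent of the midpoint $(\xi_i+\xi_{i+1})/2$, which has the centered Gaussian density $\nu$ of covariance $\sigma_0^2I$. So the density of $(\xi_i,\xi_{i+1})$ at $(x,y)$ is
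$$\phi(y-x)\,\nu\Big(\frac{x+y}2\Big)=\phi(y-x)\sqrt{\nu(x)\nu(y)}\,\exp\Big(\frac{|y-x|^2}{8\sigma_0^2}\Big).$$
Let $\Omega$ be the event that $|\xi|^2-\sigma^2n$, $|\xi'|^2-\sigma^2n$ and $\langle\xi,\xi'\rangle$ all have absolute value at most $5\sigma^2\sqrt n$. By Chebyshev's inequality, $\Pr(\Omega)\geq4/5$. On $\Omega$ we have, for all $i$,
$$|\xi_i|\leq C_0n,\qquad|\xi_{i+1}-\xi_i|\leq C_0\sqrt n,\qquad\big||\xi_{i+1}|^2-|\xi_i|^2\big|\leq C_0n.$$
Let $\nu_0$ and $\phi_0$ be the restrictions of $\nu$ and $\phi$ to the balls of radius $C_0n$ and $C_0\sqrt n$ respectively, extended by zero. The law of $(\xi_i,\xi_{i+1})$, restricted to the event $\Omega$, then has density at most
\begin{equation}\label{density}
C\,\phi_0(y-x)\min\big(\nu_0(x),\nu_0(y)\big).
\end{equation}

\noindent
{\bf Step 2. The graph.} Divide $\R^n$ into cubes of side $h=1/\sqrt n$. Form a multigraph $H$ on the cubes, joining distinct cubes $Q,Q'$ by
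$$\Big\lceil k\int_Q\int_{Q'}\phi_0(y-x)\,dy\,dx\Big\rceil$$
edges. It is connected, locally finite and translation invariant. Fix $k$ so large that its degree $\Delta$ is at most $2kh^n$.

Replace each cube by a cloud of $\Delta$ vertices, one for each edge of $H$ at that cube. Let each edge of $H$ join its two corresponding vertices. On each cloud place an expander, that is, a graph of degree at most $d_0-1$ in which every set $S$ of at most half the vertices has at least $|S|/C$ outgoing edges. The resulting graph $G_n$ has degree at most $d_0$ and is quasi-isometric to $\Z^n$.

\medskip\noindent
{\bf Step 3. A balanced point.} Let $\cP_1,\dots,\cP_n$ be bounded partitions of $G_n$ which cut each edge at most $b$ times. Let $f_j$ be $1$ on those classes of $\cP_j$ which contain a vertex whose cube meets the half-space $\{x_j>0\}$, and $0$ on the other classes. Define $F_j:\R^n\to\{0,1\}$ on each cube as a majority value of $f_j$ on its cloud.

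Then $F_j(x)=1$ if $x_j>0$, and $F_j(x)=0$ if $x_j$ is less than some constant. Apply the Poincar\'e--Miranda theorem to the continuous functions $z\mapsto\mathbb E F_j(z+\xi)$ on a large cube. We obtain a point $z$ with $\mathbb EF_j(z+\xi)=1/2$ for all $j$. Since $\xi_0=\xi$ and $\xi_\ell=\xi'$ are independent, $F_j(z+\xi_0)\neq F_j(z+\xi_\ell)$ with probability $1/2$. Hence
\begin{equation}\label{quarter}
\sum_{i<\ell}\Pr\big(\Omega\text{ and }F_j(z+\xi_i)\neq F_j(z+\xi_{i+1})\big)\geq\frac14.
\end{equation}

\noindent
{\bf Step 4. Counting the cut edges.} Put $\omega(Q)=\sup_{x\in Q}\nu_0(x-z)$. The cubes have diameter $1$, and $\log\nu$ is $C$-Lipschitz on the ball of radius $C_0n+1$. So $\sum_Qh^n\omega(Q)\leq C$. By \eqref{density}, each term of \eqref{quarter} is at most
$$\frac Ck\sum\min\big(\omega(Q),\omega(Q')\big),$$
where the sum runs over the edges $QQ'$ of $H$ along which $F_j$ changes.

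For each such edge, either the corresponding edge of $G_n$ is cut by $\cP_j$, or $f_j$ differs from the majority value at one of its ends. Let $e_j(Q)$ be the number of edges incident to the cloud of $Q$ that are cut by $\cP_j$. By expansion, at most $Ce_j(Q)$ vertices of this cloud differ from the majority. Therefore
$$\frac14\leq\frac{C\ell}{k}\sum_Q\omega(Q)\,e_j(Q).$$
Now sum over $j$ and use $\sum_je_j(Q)\leq b\,d_0\Delta\leq2b\,d_0kh^n$. We get $n\leq C\ell b$, so $b\geq c_1\sqrt n$.
\end{proof}

\begin{remark}\label{weiss}
In the standard Cayley graph of $\Z^n$, shifted grids give arbitrarily many bounded partitions with pairwise disjoint sets of cut edges. One might hope to approach Weiss's question by finding, in every graph of subexponential growth, arbitrarily many bounded partitions that cut each edge a bounded number of times. This is impossible. Subdivide each edge of $G_n$ into $\lceil n^{1/4}\rceil$ edges and take the disjoint union over $n$. Each component has polynomial growth and the subdivision lengths tend to infinity, so the union has uniformly subexponential growth. Yet for any $n$ bounded partitions of it, some edge is cut by at least $c_1n^{1/4}/2$ of them.
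\end{remark}

\end{document}
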